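# Existence of calibrated local stochastic volatility models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global weak existence for the McKean–Vlasov equation
$$dX_t=\sigma(t,X_t)\sqrt{\lambda_t/E[\lambda_t\mid X_t]}\;dW_t,$$
which defines a local stochastic volatility model calibrated to all call prices. The equation is not regularised and there is no smallness assumption. The horizon is arbitrary, the initial value may be deterministic, and the spot–volatility correlation may be any number in $(-1,1)$. The variance $\lambda$ need not be bounded, Markovian, or a semimartingale. The result covers the Bergomi, rough Bergomi and SABR variances, and the Heston variance under the strict Feller condition.

## 1. Introduction

Let $\lambda$ be a given variance process, and let $\sigma$ be the local volatility of a market, in absolute units. The calibration problem asks for a *leverage function* $L$ such that $dX_t=L(t,X_t)\sqrt{\lambda_t}\,dW_t$ has the market's marginal laws. By the results of Dupire and Gyöngy, this leads to
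$$dX_t=L(t,X_t)\sqrt{\lambda_t}\,dW_t,\qquad L(t,x)^2\,E[\lambda_t\mid X_t=x]=\sigma(t,x)^2. \tag{1}$$
Conditional expectation is not a continuous function of the joint law, so the usual McKean–Vlasov theory does not apply. Guyon and Henry-Labordère [7, Ch. 11] state existence as an open problem. Bayer, Belomestny, Hager and Schoenmakers [2] report in November 2026 that the general case remains open.

### Previous results

- Abergel and Tachet [1] solve the Fokker–Planck equation on a bounded domain, for short time, under a smallness condition.
- Jourdain and Zhou [9] prove global existence when $\lambda$ takes finitely many values. These values must satisfy their Condition (C), which restricts their range.
- Lacker, Shkolnikov and Zhang [13] construct stationary solutions of a variant with a confining drift. They assume zero correlation and a variance bounded above and below.
- Djete [5] allows correlation, but replaces $\lambda_t$ by $c+p_X(t,X_t)\lambda_t$, where $c>0$ and $p_X$ is the density of $X_t$. He notes that his method does not reach $c=0$.
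- Mustapha [14] proves strong well-posedness of that modified equation for a time-independent, finitely valued variance, under smallness conditions.

### Assumptions and result

Let $I\subset\mathbb R$ be an open interval and $Q=(0,T)\times I$. A *market* consists of probability measures $(\mu_t)_{0\le t\le T}$ and a Borel function $\sigma:Q\to(0,\infty)$. For $0<t<T$, the measure $\mu_t$ has a density $\rho(t,\cdot)$ that vanishes outside $I$. Put $g=\sigma^2\rho$. We assume:

**(M1)** $g\in L^1(Q)$, and $\int\varphi\,d\mu_t-\int\varphi\,d\mu_0=\frac12\int_0^t\!\int g\varphi''$ for all $\varphi\in C_b^2$ and $t\le T$.

**(M2)** On each compact rectangle in $Q$, the functions $\log\rho$ and $\log\sigma$ are bounded, and Lipschitz in $x$ uniformly in $t$.

In terms of call prices $C(t,x)$, we have $\rho=\partial_{xx}C$ and $g=2\partial_tC$. When $\mu_0$ is a Dirac mass, integrability of $g$ means that $\mu_T$ has finite variance. No pointwise bound on $\sigma$ is required in the wings or as $t\to0$.

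Let $(\Omega,(\mathcal F_t),P)$ carry a $d$-dimensional Brownian motion $\mathbf B$, with first coordinate $B$, and a positive càdlàg adapted process $\lambda$. Fix $\kappa\in(-1,1)$. We assume one of the following.

**(V1)** For some $\alpha\in(0,1)$, the $\alpha$-Hölder seminorm of $\log\lambda$ on $[0,T]$ has moments of all orders, and so does $\sup_{t\le T}(\lambda_t+1/\lambda_t)$.

**(V2)** $d\lambda=(c_0-c_1\lambda)dt+\nu\sqrt\lambda\,dB$, with constants $\lambda_0,c_1,\nu>0$ and $2c_0>\nu^2$.

**(V3)** $\kappa=0$, and
$$E\int_0^T\lambda_t^k\,dt<\infty\ \text{ for all }k\geq1,\qquad E\int_0^T\lambda_t^{-k_0}\,dt<\infty\ \text{ for some }k_0>1. \tag{2}$$

Condition (2) also holds under (V1) and (V2). For (V2), the explicit Laplace transform gives $Ee^{-z\lambda_t}\le C(1+z)^{-2c_0/\nu^2}$ for $z\ge0$ and $t\le T$, which yields the negative moment.

**Theorem 1.** *Assume (M1), (M2), and one of (V1)–(V3). Then there are a Borel function $L:Q\to(0,\infty)$ and a filtered probability space, carrying a $(d+1)$-dimensional Brownian motion $(\mathbf B,B^\perp)$ and adapted processes $\lambda,X$, such that:*

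1. *$(\mathbf B,\lambda)$ has the prescribed law, and $X_0$, $B^\perp$, $(\mathbf B,\lambda)$ are independent.*
2. *$X-X_0$ is a continuous square-integrable martingale, and (1) holds with $W=\kappa B+\sqrt{1-\kappa^2}\,B^\perp$. The second identity in (1) holds a.e. on $Q$.*
3. *$X_t$ has law $\mu_t$ for every $t\in[0,T]$.*

By Fernique's theorem, (V1) holds whenever $\log\lambda$ is a Gaussian process with Hölder paths. This includes SABR, multi-factor Bergomi and rough Bergomi, with any volatility of volatility and any Hurst index. It also holds for $\lambda=F(Y)$, where $F$ is Hölder and bounded above and away from zero, and $Y$ is a diffusion with linear-growth coefficients started at a point. Case (V3) removes Condition (C) of [9] for autonomous regime switching, and in particular from the fake Brownian motions constructed there.

We do not prove uniqueness. We also do not treat $|\kappa|=1$, Heston without the strict Feller condition, or variances whose dynamics depend on $X$.

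### Method

One step of the proof uses a standard scheme, as in Buckdahn, Li and Peng [4], for mean-field equations with random coefficients. One writes the interaction as an expectation over an independent copy, freezes it to obtain a classical equation, and closes the loop by contraction.

Equation (1) is not of that form. We approximate it by equations that are, taking $\log L^2$ to be $\varepsilon^{-1}$ times the error in call prices. Call payoffs are Lipschitz, so the scheme applies.

Compactness comes from two entropies: that of $X_t$ given the whole variance path, and that of $X_t$ together with a noisy observation of $\lambda_t$. Fisher information bounds for Fokker–Planck equations go back to [3] and were applied to the stationary problem in [13]. An entropy method for a related cross-diffusion system appears in [10]. The penalisation and the coupling of the two entropies are the new ingredients.

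## 2. A periodic approximation

Extend $\mu_t$ constantly outside $[0,T]$, and extend $g$ by zero. Then $\partial_t\mu=\frac12\partial_{xx}g$ in distributions on $\mathbb R^2$. For $n\ge2$, apply the following operations to both $\mu$ and $g$:

1. Convolve in $(t,x)$ with a smooth probability kernel supported in the ball of radius $1/n$.
2. Sum over the translates in $x$ by $N_n\mathbb Z$. Choose $N_n>2n$ so large that the nonzero translates contribute at most $1/n$ in $C^1([0,T]\times[-n,n])$. This is possible because $(\mu_t)$ is tight and $g\in L^1$.
3. Multiply by $1-1/n$ and add $1/(nN_n)$.

We obtain smooth positive functions $\rho_n,g_n$ on $[0,T]\times\mathbb T$, where $\mathbb T=\mathbb R/N_n\mathbb Z$ is identified with $[-N_n/2,N_n/2)$. They satisfy
$$\partial_t\rho_n=\tfrac12\partial_{xx}g_n,\qquad \int_{\mathbb T}\rho_n=1,\qquad \iint g_n\le\iint_Qg+T/n. \tag{3}$$
Moreover, $\rho_n(0,\cdot)\to\mu_0$ weakly. On each compact rectangle $K\subset Q$, we have $\rho_n\to\rho$ and $g_n\to g$ in $L^1$, and for large $n$,
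$$|\log\rho_n|+|\log g_n|+|\partial_x\rho_n|+|\partial_xg_n|\le C_K\quad\text{on }K. \tag{4}$$

Put $\lambda^n=(\lambda\vee n^{-1})\wedge n$. **In Sections 3–5 we write $\rho,g,\lambda,N$ for $\rho_n,g_n,\lambda^n,N_n$.**

We work on the product of $\Omega$ with a space carrying three independent objects:

- a Brownian motion $B^\perp$;
- a variable $X_0\in[-N/2,N/2)$ with density $\rho_n(0,\cdot)$;
- a variable $\xi$ with a fixed density $\varpi\in C_c^\infty(-1,1)$ such that $\int\varpi'^2/\varpi<\infty$.

Write $\mathcal E[F]=E\int_0^TF_t\,dt$ and $\|F\|_k=\mathcal E[|F|^k]^{1/k}$. Inside these expressions, functions of $(t,x)$ are evaluated at $(t,X_t)$, and functions of $(t,x,y)$ at $(t,X_t,Y_t)$. Conditional expectations are taken at fixed $t$, with $X_t$ reduced modulo $N$.

## 3. Two entropy inequalities

Let $\Phi(z)=z\log z-z+1\ge0$.

**Lemma 2.** *Let $\pi_t$ be an adapted, weakly continuous process of probability measures on a flat torus of dimension at most two, with $W^{1,1}$ densities for a.e. $(t,\omega)$. Suppose that, in the weak sense,*
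$$d\pi=-\operatorname{div}(\pi V)\,dt+\pi J\,dB,\qquad E\iint\pi\,\big(|V|^2+J^2+|\nabla\log\pi|^2\big)<\infty .$$
*Let $\Theta$ be continuous, adapted, nonincreasing and $[0,1]$-valued. Let $\psi\ge0$ be smooth and deterministic. Assume that either $\psi\equiv1$ and $H_0:=E\int\Phi(\pi_0)<\infty$, or $\psi$ vanishes near $t=0,T$ and $H_0:=0$. Then*
$$0\le H_0+E\iint\Theta\Big(\psi_t\Phi(\pi)+\pi V\cdot(\psi\nabla\log\pi+\log\pi\,\nabla\psi)+\tfrac12\psi\pi J^2\Big).$$

*Proof.* A superscript $\delta$ denotes convolution with the heat kernel. The function $\pi^\delta$ lies between two positive deterministic constants. Apply Itô's formula to $\Theta\int\psi\Phi(\pi^\delta)$. The terminal value is nonnegative, the $d\Theta$ term is nonpositive, and the stochastic integral is a martingale. By Jensen's inequality, the expected initial value is at most $H_0$. Hence
$$0\le H_0+E\iint\Theta\Big(\psi_t\Phi(\pi^\delta)+(\pi V)^\delta\cdot\nabla(\psi\log\pi^\delta)+\psi\,\frac{|(\pi J)^\delta|^2}{2\pi^\delta}\Big).$$

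If $E\iint\pi F^2<\infty$, then $|(\pi F)^\delta|^2/\pi^\delta\le(\pi F^2)^\delta$, and the right side converges in $L^1$ and a.e. By generalised dominated convergence, $(\pi F)^\delta/\sqrt{\pi^\delta}\to\sqrt\pi F$ in $L^2$. We use this for $F=V$, $J$ and $\nabla\log\pi$.

The embedding $W^{1,1}\subset L^2$ gives $E\iint\pi^2<\infty$. Therefore $\Phi(\pi^\delta)\to\Phi(\pi)$ in $L^1$, and $\sqrt{\pi^\delta}\log\pi^\delta\to\sqrt\pi\log\pi$ in $L^2$. Let $\delta\to0$. ∎

### 3.1 Conditioning on the variance path

A *pair* $(a,X)$ consists of a Borel function $a$ on $[0,T]\times\mathbb T$, with $\log a\in L^\infty\cap L^2(0,T;H^1)$, and a solution of
$$dX=\sqrt{a(t,X)\lambda}\;dW$$
that starts at $X_0$ and is adapted to $\mathcal F_t\vee\sigma(X_0,B^\perp_{t'}:t'\le t)$.

Let $p_t$ be the law of $X_t$ modulo $N$ given $\mathcal F_T$. It is obtained by integrating out $(X_0,B^\perp)$, so it is $\mathcal F_t$-measurable. Put
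$$h=\partial_x\log a,\qquad s=\partial_x\log p,\qquad r=s+h .$$
The pair is *regular* if $p_t$ has a $W^{1,1}$ density for a.e. $(t,\omega)$, and $\|s\|_2+\|h\|_2<\infty$. For a regular pair, set $\rho^X=Ep$ and $g^X=aE[\lambda p]$. Then
$$\rho^XE[s\mid X]=\partial_x\rho^X,\qquad \rho^XE[a\lambda r\mid X]=\partial_xg^X. \tag{5}$$

Apply Itô's formula to a test function of $X$ and integrate out $(X_0,B^\perp)$. This gives
$$dp=\tfrac12\lambda\,\partial_{xx}(ap)\,dt-\kappa\sqrt\lambda\,\partial_x(\sqrt a\,p)\,dB .$$
For a regular pair, Lemma 2 applies with $V=-\frac12a\lambda r$ and $J=-\kappa\sqrt{a\lambda}\,(r-h/2)$. It yields the **fine inequality**
$$\mathcal E\big[\Theta\psi a\lambda\{rs-\kappa^2(r-h/2)^2\}\big]\le2H_0+2E\iint\Theta\psi_t\Phi(p)-\mathcal E[\Theta\psi_xa\lambda r\log p]. \tag{6}$$
The expression in braces satisfies
$$rs-\kappa^2(r-h/2)^2=(1-\kappa^2)(r-h/2)^2-h^2/4. \tag{7}$$
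Taking $\Theta=\psi=1$, we obtain
$$\|s\|_2^2+\|r\|_2^2\le C(1+\|h\|_2^2), \tag{8}$$
where $C$ depends on the pair only through $\sup|\log a|$.

The Fisher information $\int p_x^2/p$ equals $\sup_\varphi\int(2\varphi'-\varphi^2)p$, so it is convex and weakly lower semicontinuous. By Fatou's lemma, a uniform bound on $\|s\|_2$ passes to the limit whenever $X^j_t\to X_t$ in $L^2$ for all $t$.

**Lemma 3.** *If $\log a$ is bounded, and Lipschitz in $x$ uniformly in $t$, then the pair is regular.*

*Proof.* Suppose first that $a$ is smooth in $x$ with bounded derivatives. The equation then generates a flow $\Psi_t$ of diffeomorphisms of $\mathbb T$, and $1/\Psi_t'$ and $\Psi_t''$ have bounded moments of all orders [11]. Given $\mathcal F_T$ and $B^\perp$, the law of $X_t$ has Fisher information
$$\int\rho_0\,\big|(\rho_0'/\rho_0-\Psi_t''/\Psi_t')/\Psi_t'\big|^2,\qquad\rho_0=\rho(0,\cdot).$$
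By convexity, $\|s\|_2<\infty$.

In general, mollify $\log a$ in $x$. The solutions converge in $L^2$, and (8) bounds $\|s\|_2$ uniformly. ∎

### 3.2 Conditioning on a noisy observation

An *observation* is a process $Y=Z+w\xi$, reduced modulo some $N'\ge2$, with the following properties:

- $Z$ and $w$ are $(\mathcal F_t)$-adapted;
- $dZ=b\,dt+\gamma\,dB$, with $\gamma$ constant;
- $w\in(0,\frac12]$ is absolutely continuous;
- $\|b\|_2+\|\dot w\|_2+\|1/w\|_2<\infty$.

For a regular pair, $(X_t,Y_t)$ has the density $\bar p=E[p(t,x)\,w^{-1}\varpi((y-Z)/w)]$, periodised in $y$. Differentiating this formula gives
$$\bar s:=\partial_x\log\bar p=E[s\mid X,Y],\qquad q:=\partial_y\log\bar p=E\Big[\frac{\varpi'(\xi)}{w\varpi(\xi)}\Bigm|X,Y\Big].$$
In particular, $\|q\|_2\le C\|1/w\|_2$. Put $\bar r=\bar s+h=E[r\mid X,Y]$ and $\beta=b+\dot w\xi$.

For a smooth function $\varphi(x,y)$,
$$\frac d{dt}E\varphi(X,Y)=E\big[\tfrac12a\lambda\varphi_{xx}+\kappa\gamma\sqrt{a\lambda}\,\varphi_{xy}+\tfrac12\gamma^2\varphi_{yy}+\beta\varphi_y\big].$$
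Integrate the first two terms by parts in $x$ against $p$, and the third in $y$ against $\bar p$. We find $\partial_t\bar p+\operatorname{div}(\bar pV)=0$, where
$$V=E\big[\big(-\tfrac12a\lambda r,\ \ \beta-\kappa\gamma\sqrt{a\lambda}\,(r-h/2)-\tfrac12\gamma^2q\big)\bigm|X,Y\big].$$
Apply Lemma 2 with $J=0$ and $\Theta=1$. Since $\int\psi_t\,dt=0$, we obtain the **coarse inequality**
$$\begin{aligned}\tfrac12\mathcal E[\psi a\lambda r\bar s]\le{}&H_0+\mathcal E[\psi_t(\log\bar p-1)]-\tfrac12\mathcal E[\psi_xa\lambda r\log\bar p]\\&+\mathcal E\big[\big(\beta-\kappa\gamma\sqrt{a\lambda}\,(r-h/2)-\tfrac12\gamma^2q\big)(\psi q+\psi_y\log\bar p)\big].\end{aligned} \tag{9}$$

The next lemma gives an observation that tracks $\log\lambda$ and has $\gamma=0$. For this observation, the correlation disappears from (9).

**Lemma 4.** *Assume (V1) or (V2). There is a continuous, adapted, nondecreasing process $R$ with*
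$$\lambda_t\vee\lambda_t^{-1}\le R_t\le e^2\sup_{t'\le t}(\lambda_{t'}\vee\lambda_{t'}^{-1})$$
*and the following property. For each $\eta\in(0,\frac12]$ there is an observation with $\gamma=0$ and $w=\eta/R^2$, such that*
$$|Y-\log\lambda|\le2w,\qquad\|\beta\|_k+\|1/w\|_k\le C_{k,\eta}\quad\text{for all }k<\infty.$$
*Under (V1), the constants do not depend on $n$.*

*Proof.* Let $\ell=\log\lambda$, extended by $\ell_0$ to negative times. For some $\alpha$, its $\alpha$-Hölder seminorm has all moments. Under (V2) this follows from Kolmogorov's criterion and the truncation. Under (V1) the moments are bounded uniformly in $n$.

Put $j=3/\alpha$ and
$$G_t=1+\iint_{[0,t]^2}|\ell_u-\ell_v|^j\,|u-v|^{-3}\,du\,dv .$$
Then $G$ is absolutely continuous and $\dot G$ has all moments. The Garsia–Rodemich–Rumsey inequality [6] gives $|\ell_u-\ell_v|^j\le C_jG_t|u-v|$ for $u,v\le t$.

Let $w\in(0,1]$ be adapted and absolutely continuous, with $\dot w$ and $1/w$ having all moments. Set
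$$\tau=\frac{w^j}{C_jG},\qquad Z_t=\frac1{\tau_t}\int_{t-\tau_t}^t\ell_u\,du .$$
Then $|Z-\ell|\le w$. Also $\tau\dot Z=\ell_t-(1-\dot\tau)\ell_{t-\tau}-\dot\tau Z$, so $\dot Z$ has all moments.

Apply this construction first with $w=1$, obtaining $Z^1$. Set $R_t=\exp(1+\max_{u\le t}|Z^1_u|)$, so that $|\dot R|\le R|\dot Z^1|$. Then apply it with $w=\eta/R^2$. Take $N'=2\log n+4$, so that reduction modulo $N'$ does not affect $Y$. ∎

For this observation we write $\bar\lambda=e^Y$. It satisfies
$$|\bar\lambda/\lambda-1|+|\lambda/\bar\lambda-1|\le C\eta/R^2. \tag{10}$$

## 4. Solving the periodic problem

**Proposition 5.** *For each $n$ there is a regular pair with $\rho^X=\rho$ and $g^X=g$.*

In the proof, constants may depend on $n$ but not on $\varepsilon$. Dependence on $\eta$ is always displayed.

**Step 1: a Lipschitz mean-field equation.** Choose $A$ with $e^A\ge n\sup(g/\rho+\rho/g)$. Let $\Gamma$ be the mean-zero Lipschitz function on $\mathbb T$ with $\Gamma''=\delta_0-1/N$. It is the periodic analogue of a call payoff. Let $E'$ denote expectation over an independent copy $X'$ of $X$, and define
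$$U(t,x)=(\Gamma*\rho(t,\cdot))(x)-E'\Gamma(x-X'_t)+\frac1{2N}\Big(\int_0^t\!\!\int_{\mathbb T} g-E'(X'_t-X_0')^2\Big).$$
For $\varepsilon>0$, consider
$$dX=\sqrt{a(t,X)\lambda}\,dW,\qquad a=\exp\big((-A)\vee(U/\varepsilon)\wedge A\big). \tag{11}$$

Consider adapted, $L^2$-continuous processes starting at $X_0$ with $E(X_t-X_0)^2\le Tne^A$. On this set, $\sqrt a$ is Lipschitz in $x$ and in $X_t\in L^2$. Freezing the process inside $U$ gives a classical Lipschitz SDE, whose solution lies in the same set. By Itô's isometry, this map is a contraction for the norm $\sup_te^{-ct}(EX_t^2)^{1/2}$ when $c=c(\varepsilon)$ is large. So (11) has a solution, and the pair is regular by Lemma 3.

Write $\rho^\varepsilon=\rho^X$, $M^\varepsilon=E[\lambda p]$ and $g^\varepsilon=aM^\varepsilon$. These functions belong to $L^1(0,T;W^{1,1})$. They satisfy $\rho^\varepsilon/n\le M^\varepsilon\le n\rho^\varepsilon$ and $\partial_t\rho^\varepsilon=\frac12\partial_{xx}g^\varepsilon$. Together with (3), this gives
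$$U(0,\cdot)=0,\qquad U_{xx}=\rho-\rho^\varepsilon,\qquad 2U_t=g-aM^\varepsilon .$$

**Step 2: the cutoff is inactive.** The map $t\mapsto U(t,\cdot)$ is the integral of a $C(\mathbb T)$-valued function, and $U(t,\cdot)\in C^2$ for a.e. $t$. Thus $\max_xU$ is absolutely continuous. For a.e. $t$, its derivative equals $U_t$ at any maximum point.

At a maximum point, $\rho^\varepsilon\ge\rho$. If the maximum exceeds $\varepsilon A$, then $2U_t\le g-e^A\rho/n\le0$ there. Hence $U\le\varepsilon A$. Similarly, at a minimum below $-\varepsilon A$ we would have $2U_t\ge g-e^{-A}n\rho\ge0$, so $U\ge-\varepsilon A$.

Therefore $u:=\log a=U/\varepsilon$ satisfies
$$|u|\le A,\qquad\varepsilon u_{xx}=\rho-\rho^\varepsilon,\qquad2\varepsilon u_t=g-g^\varepsilon. \tag{12}$$
Since $h=u_x$, we obtain three relations:
$$\begin{aligned}\int h^2(\rho-\rho^\varepsilon)\,dx&=\varepsilon\int h^2h_x\,dx=0,\\ \int h\,\partial_x(\rho^\varepsilon-\rho)\,dx&=\varepsilon\int h_x^2\,dx\ge0,\\ \iint h\,\partial_x(g-g^\varepsilon)\,dx\,dt&=\varepsilon\int h(T,x)^2dx\ge0 .\end{aligned} \tag{13}$$
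The first two hold for a.e. $t$. For the third, note that $h$ is bounded and $2\varepsilon h_t=\partial_x(g-g^\varepsilon)\in L^1$. The first relation says that $\|h\|_2^2=\iint\rho h^2$.

**Step 3: a bound uniform in $\varepsilon$.** Under (V1) or (V2), take the observation of Lemma 4. Its initial density $\bar p_0$ is bounded and does not depend on $\varepsilon$. So (9) with $\psi=1$ gives
$$\mathcal E[a\lambda r\bar s]\le C_\eta .$$
Under (V3), the same bound follows from (6) if we set $\bar s=s$, $\bar r=r$ and $\bar\lambda=\lambda$.

By (5) and (13),
$$\mathcal E[a\lambda rh]=\iint h\,g^\varepsilon_x\le\iint h\,g_x\le C\|h\|_2 .$$
By (10) and conditioning,
$$\mathcal E[a\lambda r\bar r]\ge\mathcal E[a\bar\lambda\bar r^2]-C\eta\|r\|_2^2 .$$
Since $\bar r=\bar s+h$, these estimates and (8) give
$$\|\bar r\|_2^2\le C_\eta+C\|h\|_2+C\eta\|h\|_2^2 .$$

On the other hand, (5) and (13) give
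$$\|h\|_2^2=\mathcal E[h\bar r]-\iint h\rho^\varepsilon_x\le\mathcal E[h\bar r]-\iint h\rho_x\le\|h\|_2(\|\bar r\|_2+C).$$
Fix $\eta$ small. The last two displays and (8) imply
$$\iint h^2+\|s\|_2^2\le C. \tag{14}$$

**Step 4: convergence of the coefficient.** We use the following compactness fact, here and in Section 6.

> **(K)** Let $M_j\ge0$ have spatial masses dominated by an integrable function of $t$. Suppose that $M_j(t,\cdot)$ converges vaguely for a.e. $t$. Suppose also that $M_j(t,x+z)-M_j(t,x)\to0$ in $L^1_{\rm loc}(dt\,dx)$ as $z\to0$, uniformly in $j$. Then $M_j$ converges in $L^1_{\rm loc}$.

Indeed, spatial mollifications of $M_j$ converge by dominated convergence, and they approximate $M_j$ uniformly in $j$.

The laws of $(X^\varepsilon,\lambda)$ are tight. Along a subsequence, $M^\varepsilon(t,\cdot)$ therefore converges weakly for a.e. $t$. By (14), $\iint|\partial_xM^\varepsilon|\le C$. So (K) gives $M^\varepsilon\to M$ in $L^1$. By (12), $\rho^\varepsilon(t,\cdot)\to\rho(t,\cdot)$ weakly, and hence $\rho/n\le M\le n\rho$. Define $a^0=g/M$.

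Again by (12), the functions
$$g-a^\varepsilon M^\varepsilon=2\varepsilon\,\partial_tu^\varepsilon\qquad\text{and}\qquad M^\varepsilon-g/a^\varepsilon=2\varepsilon\,\partial_te^{-u^\varepsilon}$$
tend to zero in distributions. It follows that $a^\varepsilon\to a^0$ and $1/a^\varepsilon\to1/a^0$ weakly-$*$ in $L^\infty$. Consequently
$$\iint\frac{(a^\varepsilon-a^0)^2}{a^\varepsilon a^0}=\iint\Big(\frac{a^\varepsilon}{a^0}+\frac{a^0}{a^\varepsilon}-2\Big)\to0 .$$

Put $L^\varepsilon=\sqrt{a^\varepsilon}$. By (14) and the inequality $\sup|F|^2\le C\|F\|_{L^2}\|F\|_{H^1}$, we have $L^\varepsilon\to\sqrt{a^0}$ in $L^2(0,T;C(\mathbb T))$. Also $\log a^0\in L^2(0,T;H^1)$.

**Step 5: convergence of the processes.** We use the argument of Yamada and Watanabe [15]. Choose $\varphi_j\in C^2$, with $\varphi_j''$ bounded, such that
$$|x|-1/j\le\varphi_j(x)\le|x|,\qquad0\le\varphi_j''(x)\le\frac2{j|x|}.$$
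We have $|L^\varepsilon(t,x)-L^\varepsilon(t,x')|^2\le|x-x'|\int_{\mathbb T}|\partial_xL^\varepsilon(t,\cdot)|^2$. Itô's formula and (14) then give
$$E|X_t^\varepsilon-X_t^{\varepsilon'}|\le\frac Cj+C_j\int_0^T\sup_x|L^\varepsilon-L^{\varepsilon'}|^2dt .$$
The martingales $X^\varepsilon$ are bounded in $L^4$. So they converge in $L^2$, uniformly in time, to a solution $X$ of the equation with coefficient $a^0$.

For this pair, $\rho^X=\rho$ and $g^X=a^0M=g$. It is regular by (14) and lower semicontinuity. ∎

## 5. An estimate independent of $n$

Let $(a,X)$ be the pair from Proposition 5. Fix a compact rectangle $K\subset Q$ and a smooth function $\zeta$ supported in $K$, with $0\le\zeta\le1$. Put $\chi=\zeta^4$. From now on, $n$ is large and **constants do not depend on $n$**.

**Proposition 6.** $\ \mathcal E[\chi|h|]\le C$.

### 5.1 Preliminary bounds

Since $aE[\lambda\mid X]=g/\rho$, the bound (4) and Jensen's inequality give
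$$a\le CE[1/\lambda\mid X],\qquad1/a\le CE[\lambda\mid X]\qquad\text{on }K .$$
By (2) and Hölder's inequality, there is $k_1>1$ such that
$$\big\|\mathbf 1_K\big(a+a\lambda+(a\lambda)^{-1}\big)\big\|_{k_1}\le C,\qquad\|\mathbf 1_K/a\|_k\le C_k\quad\text{for all }k<\infty. \tag{15}$$
Under (V1), $\mathbf 1_Ka$ also has bounded moments of all orders.

Set $\Theta=1/R$ under (V1), and $\Theta=1$ otherwise. Define
$$\mathsf F=\mathcal E[\Theta\chi a\lambda r^2].$$
This quantity and the similar ones below are finite for each $n$, because the pair is regular.

**Lemma 7.** *For every $k<\infty$, and every observation with $\|Y\|_2\le C$,*
$$\|\zeta\log p\|_k\le C_k\log(e+\mathsf F),\qquad\|\zeta\log\bar p\|_k\le C_k\log\big(e+\mathcal E[\chi q^2]\big).$$

*Proof.* We use the elementary bound $\|\log^+F\|_k\le C_k\log(e+\mathcal E[F])$ for $F\ge0$. The negative parts of the logarithms are then controlled by
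$$\mathcal E[\mathbf 1_K/p]\le|K|,\qquad\mathcal E\Big[\frac{\mathbf 1_K}{\bar p\,(1+Y^2)}\Big]\le4|K| .$$

For the positive part of $\log p$, observe that
$$\sup_x\chi ap\le\int|\partial_x(\chi ap)|\,dx\le C\int\mathbf 1_Kap\,dx+\int\chi apr^2dx .$$
Thus $\mathcal E[\Theta\lambda\chi ap]\le C(1+\mathsf F)$. Moreover,
$$\log^+p\le\log^+(\Theta\lambda\chi ap)+|\log(\Theta\lambda a)|+4|\log\zeta| .$$
Multiply by $\zeta$ and use (15) and the moments of $R$. This proves the first bound.

In the same way, $\sup_y\bar p\le\rho\,(1+E[|q|\mid X])$. So $\mathcal E[\chi\bar p]\le C(1+\mathcal E[\chi q^2])$, which gives the second bound. ∎

Take $\psi=\chi$ in (6). We have $|\chi_t|\le C\zeta$ and $|\chi_x|\le C\zeta\sqrt\chi$. By Lemma 7, (15) and Hölder's inequality, the right side of (6) is at most $C(1+\mathsf F^{1/2})\log(e+\mathsf F)$. Hence
$$\mathcal E\big[\Theta\chi a\lambda\{rs-\kappa^2(r-h/2)^2\}\big]\le C(1+\mathsf F)^{3/4}. \tag{16}$$
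We also record the following consequence of (5):
$$h=E[r\mid X]-\partial_x\log\rho. \tag{17}$$

### 5.2 Proof of Proposition 6 under (V3)

By (17), (4) and (15),
$$\mathcal E[\chi|h|]\le C+\mathcal E[\chi|r|]\le C(1+\mathsf F^{1/2}).$$
Since $\kappa=0$, identity (5) shows that the left side of (16) equals
$$\mathsf F-\iint\chi hg_x\ \ge\ \mathsf F-C\mathcal E[\chi|h|].$$
Thus $\mathsf F\le C$, and the claim follows. ∎

### 5.3 Proof of Proposition 6 under (V1)

Take the observation of Lemma 4, with $\eta$ to be chosen. Constants written $C$ do not depend on $\eta$. Put
$$\mathsf G=\mathcal E[\chi a(\bar\lambda\bar r^2+\bar s^2)],\qquad\mathsf H=\mathcal E[\Theta\chi a\lambda h^2].$$
We have $R^{-2}\le\Theta\lambda\le1\wedge\lambda$ and $h=\bar r-\bar s$. Together with (7) and (16), this gives
$$\mathsf H\le C\mathsf G,\qquad\mathsf F\le C(1+\mathsf H)\le C(1+\mathsf G). \tag{18}$$
By Cauchy–Schwarz and the moment bounds,
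$$\mathcal E[\chi(1+a)|h|]\le\mathsf H^{1/2}\,\mathcal E\Big[\mathbf 1_K\frac{(1+a)^2R^2}{a}\Big]^{1/2}\le C\mathsf G^{1/2}. \tag{19}$$
It remains to bound $\mathsf G$.

Apply (9) with $\psi=\chi(t,x)\,\theta(y)$, where $\theta$ is smooth, positive and periodic, and equals $1+e^{-y}$ on $[-\log n-1,\log n+1]$. Here $\gamma=0$, $|\theta(Y)|+|\theta'(Y)|\le CR$ and $\|q\|_2\le C_\eta$. By Lemmas 4 and 7, all moments of $\beta$ and of $\zeta\log\bar p$ are bounded in terms of $\eta$. Hölder's inequality gives
$$\mathsf D:=\mathcal E[\chi a\theta\lambda r\bar s]\le C_\eta(1+\mathsf F^{1/2}). \tag{20}$$

We now bound $\mathsf D$ from below. By (10),
$$|\theta\lambda-(\bar\lambda+1)|\le C\eta/R\le C\eta\sqrt{\Theta\lambda},\qquad|\bar\lambda-\lambda|\le C\eta\,\Theta\lambda .$$
The first of these bounds, followed by conditioning on $(X,Y)$, gives
$$\mathsf D\ge\mathcal E[\chi a(\bar\lambda+1)\bar r\bar s]-C\eta\,\mathsf F^{1/2}\mathsf G^{1/2}.$$
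The weight $\theta$ was chosen because of the identity
$$(\bar\lambda+1)\bar r\bar s=\bar\lambda\bar r^2+\bar s^2+h\bar s-h\bar\lambda\bar r .$$
Its last two terms are determined, up to a small error, by the market data. Indeed, (5) gives
$$\mathcal E[\chi ah\bar s]=\iint\chi ah\rho_x,\qquad\mathcal E[\chi ah\bar\lambda\bar r]=\iint\chi hg_x+\mathcal E[\chi ah(\bar\lambda-\lambda)r].$$
By (4) and (19), both integrals are at most $C\mathsf G^{1/2}$ in absolute value. The last expectation is at most $C\eta\,\mathsf H^{1/2}\mathsf F^{1/2}$ in absolute value.

Combining these bounds with (18) and (20), we obtain
$$\mathsf G\le C\eta(1+\mathsf G)+C_\eta(1+\mathsf G^{1/2}).$$
Choose $\eta$ with $C\eta\le\frac12$. Then $\mathsf G$ is bounded uniformly in $n$, and (19) proves the claim. ∎

### 5.4 Proof of Proposition 6 under (V2)

Let $f$ be the square root of the untruncated variance. Then $df=b\,dt+\gamma\,dB$, where
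$$\gamma=\frac\nu2,\qquad b=\frac{c_0-\nu^2/4}{2f}-\frac{c_1f}2 .$$
By (2), $\|b\|_2<\infty$. Use the observation $Y=f+\delta\xi$, with $N'=1/\delta$.

Let $F_\delta(y)$ be $\operatorname{dist}(y,N'\mathbb Z)$, truncated to $[n^{-1/2},n^{1/2}]$. This function is periodic and 1-Lipschitz. Put
$$\bar f=F_\delta(Y),\qquad S=\sqrt a\,\bar f\,\bar r,\qquad\mathsf G=\mathcal E[\chi(S^2+q^2)].$$

Fix $n$ and let $\delta\to0$. Then $\bar f\to\sqrt\lambda$ pointwise and boundedly. With errors that tend to zero in $\|\cdot\|_2$,
$$E[\sqrt{a\lambda}\,r\mid X,Y]=S+o(1),\quad E[a\lambda r\mid X,Y]=\sqrt a\,\bar fS+o(1),\quad\sqrt{a\lambda}\,h=\sqrt a\,\bar fh+o(1).$$
Insert these relations into (9) with $\psi=\chi$, and use $\bar s=\bar r-h$, identity (5) and Lemma 7. We get
$$\begin{aligned}\tfrac12\mathcal E[\chi(S^2+2\kappa\gamma Sq+\gamma^2q^2)]\le{}&\mathcal E[\chi_t(\log\bar p-1)]-\tfrac12\mathcal E[\chi_x\sqrt a\,\bar fS\log\bar p]+\mathcal E[\chi bq]\\&+\tfrac12\iint\chi hg_x+\tfrac12\kappa\gamma\,\mathcal E[\chi\sqrt a\,h\bar fq]+o(1)(1+\mathsf G^{1/2}).\end{aligned}$$

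Since $|\kappa|<1$, the left side is at least $c\,\mathsf G$, with $c>0$ independent of $n$ and $\delta$. For $\delta$ small, depending on $n$, the first three terms on the right are at most $C(1+\mathsf G)^{3/4}$, by Lemma 7 and (15).

Integration by parts in $y$ gives
$$\mathcal E[\chi\sqrt a\,h\bar fq]=-\mathcal E[\chi\sqrt a\,hF_\delta'(Y)].$$
So the fourth and fifth terms are at most $C\mathcal E[\chi(1+\sqrt a)|h|]$. Use (17), in which $E[r\mid X]=E[\bar r\mid X]$. For small $\delta$, the bounds (2) and (15) give
$$\mathcal E[\chi(1+\sqrt a)|h|]\le C+C\mathsf G^{1/2}\,\mathcal E\big[\mathbf 1_K(1+1/a)\bar f^{-2}\big]^{1/2}\le C(1+\mathsf G^{1/2}).$$
Hence $\mathsf G\le C(1+\mathsf G)^{3/4}$. So $\mathsf G\le C$, and the last display proves the claim. ∎

## 6. Proof of Theorem 1

We restore the index $n$. Let $(a_n,X^n)$ be the pairs from Proposition 5, and put
$$v^n_t=a_n(t,X_t^n)\lambda_t^n,\qquad M_n=g_n/a_n .$$
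Thus $M_n(t,x)\,dx=E[\lambda^n_t;\ X_t^n\bmod N_n\in dx]$.

**Tightness.** For every compact rectangle $K\subset Q$, (3) gives
$$\limsup_n\mathcal E[v^n\mathbf 1_{K^c}]\le\iint_{Q\setminus K}g .$$
By (15), $v^n\mathbf 1_K$ is bounded in $L^{k_1}$. Hence $(v^n)$ is uniformly integrable for $dt\otimes P$. For $t'<t$ and any $c>0$,
$$\langle X^n\rangle_t-\langle X^n\rangle_{t'}\le c(t-t')+\int_0^Tv_u^n\mathbf 1_{\{v_u^n>c\}}\,du .$$
So the quadratic variations are tight in $C[0,T]$, and therefore so are the continuous martingales $X^n$ [8, VI.4.13].

Pass to a subsequence along which
$$(X^n,\lambda^n,\mathbf B,B^\perp)\Longrightarrow(X,\lambda,\mathbf B,B^\perp),$$
using the Skorokhod topology for $\lambda^n$. Independence of the Brownian increments from the past passes to the limit. So does the independence asserted in part 1. In particular, $(\mathbf B,B^\perp)$ is a Brownian motion in the usual filtration generated by the limit.

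**Marginals.** By tightness, $P(\sup_t|X^n_t|\ge N_n/2)\to0$. Reduction modulo $N_n$ therefore has no effect in the limit. Since $\rho_n\to\rho$ in $L^1_{\rm loc}(Q)$, the law of $X_t$ is $\mu_t$ for a.e. $t$. By continuity, this holds for every $t$. This proves part 3.

**Conditional expectations.** Let $m(t,x)$ be a Borel version of $E[\lambda_t\mid X_t=x]$ with values in $(0,\infty)$. Put
$$M=\rho m,\qquad L=\sigma/\sqrt m=\sqrt{g/M}.$$
Then the second identity in (1) holds.

Since $\lambda^n\le\lambda+1$, we have $M_n(t,\cdot)\to M(t,\cdot)$ vaguely for a.e. $t$, with masses at most $E\lambda_t+1$. On every compact rectangle in $Q$, two further bounds hold:

- $M_n$ is bounded in $L^2$, by (2) and (4);
- $\partial_x\log M_n=\partial_x\log g_n-\partial_x\log a_n$ is bounded in $L^1$, by (4) and Proposition 6.

For $y,y'>0$ we have $|y-y'|\le(y+y')\,|\log y-\log y'|^{1/2}$. By Cauchy–Schwarz, it follows that, locally in $Q$,
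$$\iint|M_n(t,x+z)-M_n(t,x)|\le C|z|^{1/2}.$$
By (K), $M_n\to M$ in $L^1_{\rm loc}(Q)$.

**The stochastic equation.** Extend $g_n$ by zero outside $|x|<N_n/2$. By (3) and local convergence, $\sqrt{g_n}\to\sqrt g$ in $L^2((0,T)\times\mathbb R)$.

Let $\tilde L\in C_c(Q)$, extended periodically when it is evaluated at $X^n$. Doob's inequality gives
$$E\sup_{t\le T}\Big|X^n_t-X_0^n-\int_0^t\tilde L(u,X_u^n)\sqrt{\lambda_u^n}\,dW_u\Big|^2\le4\iint\big|\sqrt{g_n}-\tilde L\sqrt{M_n}\big|^2 .$$
The right side tends to $4\iint_Q|L-\tilde L|^2M$.

The integrands $\tilde L(\cdot,X^n)\sqrt{\lambda^n}$ converge in law in the Skorokhod topology, jointly with $X^n$ and the Brownian motions. The stochastic integrals therefore converge jointly as well [12, Theorem 2.2]. By Fatou's lemma,
$$E\sup_{t\le T}\Big|X_t-X_0-\int_0^t\tilde L(u,X_u)\sqrt{\lambda_u}\,dW_u\Big|^2\le4\iint_Q|L-\tilde L|^2M .$$

Finally, $\iint_QL^2M=\iint_Qg<\infty$, so we may let $\tilde L\to L$ in $L^2(Q,M\,dt\,dx)$. By Itô's isometry,
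$$X_t=X_0+\int_0^tL(u,X_u)\sqrt{\lambda_u}\,dW_u,\qquad0\le t\le T,$$
and the integral is a square-integrable martingale. This proves part 2 and completes the proof. ∎
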